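\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem}
\usepackage[square]{natbib}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\IPC}{{\sf IPC}}
\newcommand{\NNIL}{{\sf NNIL}}
\newcommand{\lag}{{\sf lag}}
\newcommand{\lcal}{\mathcal{L}}
\newcommand{\mcal}{\mathcal{M}}
\newcommand{\cto}{c_{\to}}
\newcommand{\up}{{\uparrow}}
\newcommand{\dep}{{\sf dp}}
\newcommand{\inp}{{\sf in}}
\newcommand{\out}{{\sf out}}

\begin{document}
\title{Bounded nesting of implications in intermediate logics:\\
local tabularity is $\Pi^0_2$-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An extension of intuitionistic propositional logic $\IPC$ is locally tabular if it has
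finitely many inequivalent formulas in each finite set of atoms. We prove that no
algorithm decides, given a formula $A$, whether $\IPC+A$ is locally tabular. More
precisely, the problem is $\Pi^0_2$-complete. In algebraic terms, this is the complexity of
local finiteness for finitely based varieties of Heyting algebras. We also show that the
nesting of implications needed for $n$ atoms in a finitely axiomatized locally tabular
logic can outgrow any prescribed computable function of $n$.
\end{abstract}
\tableofcontents

\section{Introduction}
Mojtaba Mojtahedi \citep{Moj} extends Ghilardi's theory of unification in $\IPC$
\citep{Ghil99} to unification relative to the class $\NNIL$ of \citep{NNIL}, as a step
towards the provability logic of Heyting Arithmetic \citep{PLHA}. His argument rests on a
finiteness property. Over finitely many atoms there are only finitely many inequivalent
$\NNIL$ formulas, and their nesting of implications can be bounded. The first fact makes
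relative projections definable, and the second makes projective resolutions finite.

The full language of $\IPC$ lacks this property already for one atom. The extensions of
$\IPC$ in which the full language has it are called \emph{locally tabular}. Unification in
these logics can be studied through finite projective algebras \citep{Ghil04}. They are
also exactly the logics in which the greatest lower bounds used in \citep{Moj} exist for
every class of formulas that contains $\bot$ and is closed under disjunction
(Lemma~\ref{lt}). So one would like to recognize them from their axioms.

In transitive modal logic the situation is well understood. A normal extension of
${\sf K4}$ is locally tabular iff it has finite depth \citep{Seg,Mak}, and above ${\sf S4}$
this gives a decision procedure. Above $\IPC$, finite depth is sufficient but not
necessary, as the logic of chains shows. There are continuum many maximal logics that are
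not locally tabular \citep{Mar}. Guram Bezhanishvili and Revaz Grigolia asked whether it is
enough to inspect formulas in two atoms \citep{BG}, and \citep{HMMQ} shows that no fixed
number of atoms is enough. Whether local tabularity of $\IPC+A$ is decidable is an old
problem, usually attributed to Maksimova. It is left open in \citep[Chapter 17]{CZ}, and we
know of no later solution.

Our main result (Theorem~\ref{main}) answers it negatively and gives the exact complexity:
\begin{center}
\emph{The set $\{A:\IPC+A\text{ is locally tabular}\}$ is $\Pi^0_2$-complete.}
\end{center}
In particular, neither this set nor its complement is recursively enumerable. It follows
that one cannot even compute from $A$ a number of atoms that it would be enough to inspect
(Corollary~\ref{cor-atoms}). The construction also shows that the linear bound on nesting
for $\NNIL$ has no computable analogue valid for all finitely axiomatized locally tabular
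logics (Corollary~\ref{cor-growth}).

Many properties of intermediate logics were shown undecidable by simulating counter
machines \citep{CZ93,CZ}. The frames used there contain an infinite, finitely generated
ladder on which the counters are marked. The ladder is present whatever the machine does,
so these frames do not help with local tabularity. We need frames whose growth
\emph{is} the computation.

Our frames consist of levels, and each point sees all but at most two points of the
preceding level. Frames with almost complete connections between levels, in which one
identification of points spreads downwards, occur in \citep{HMMQ}, the closest earlier work
we know, and we borrow that idea. What we add is a way to make the levels follow a machine
(Section~\ref{sec-frames}), together with finitely many axioms which force every deep,
finitely generated frame to contain a long run (Section~\ref{sec-logic}).

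\section{Preliminary definitions and facts}
Here we fix notation and collect what we need about frames and machines. Apart from
elementary facts and the universality of counter machines, only Theorems~\ref{jankov}
and~\ref{fg} are used without proof.

\subsection{Propositional language}\label{sec-lang}
Formulas are built from atoms and $\bot$ by $\wedge$, $\vee$ and $\to$. The set of formulas
in the first $n$ atoms is $\lcal_n$. A \emph{logic} is a set of formulas that contains
$\IPC$ and is closed under modus ponens and substitution. The least logic containing $A$ is
$\IPC+A$. For a logic $\Lambda$, we write $\lcal_n/\Lambda$ for the Heyting algebra of
$\lcal_n$ modulo $\Lambda$-provable equivalence. We call $\Lambda$ \emph{locally tabular} if
all these algebras are finite.

Let $\cto(A)$ be the nesting depth of $\to$ in $A$. Given $n$ and $j$, one can compute a
finite list $\lcal_{n,j}$ of representatives, modulo $\IPC$, for the formulas of $\lcal_n$
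with $\cto\le j$. Indeed, it suffices to form disjunctions of conjunctions of atoms and,
if $j>0$, of implications between members of $\lcal_{n,j-1}$.

\subsection{Kripke frames}\label{sec-kripke}
A \emph{frame} is a partially ordered set, and formulas are evaluated by upsets. Put
$\up x:=\{y:x\le y\}$. A frame is \emph{rooted} if it has a least point. A
\emph{p-morphism} is a map $f$ with $f[\up x]=\up f(x)$ for all $x$. We call $H$ a
\emph{reduct} of $G$ if there is a p-morphism from $\up w$ onto $H$ for some $w\in G$.

\begin{theorem}[\citealp{Jan}; see {\citealp[Chapter 9]{CZ}}]\label{jankov}
From a finite rooted frame $H$ one can compute a formula $\chi(H)$ which is refuted in a
finite frame $G$ iff $H$ is a reduct of $G$.
\end{theorem}

For a finite frame $G$ we use the following notions.
\begin{itemize}
\item The \emph{depth} $\dep(x)$ is the largest $d$ such that there is a chain
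$x=x_0<\dots<x_d$. The set of points of depth $d$ is $G_d$. The depth of a rooted frame is
that of its root.
\item A \emph{node} is a point comparable with all points.
\item $x$ \emph{misses} $y$ if $\dep(x)=\dep(y)+1$ and $x\not<y$.
\item $M(x)$ is the set of points that $x$ misses, and $N(y)$ is the set of points that
miss $y$.
\item $x$ is \emph{full} if $M(x)=\emptyset$.
\end{itemize}
Define
\[
\lag:=(q\to r)\vee\bigl(r\to(p_1\vee(p_1\to(p_2\vee(p_2\to(p_3\vee(p_3\to q))))))\bigr).
\]

\begin{lemma}\label{lag}
A finite rooted frame validates $\lag$ iff no point is incomparable with all points of a
four-element chain. In that case $\dep(x)\ge\dep(y)+3$ implies $x<y$.
\end{lemma}
\begin{proof}
A refutation gives a point $y$ forcing $q$ but not $r$, and a chain $x_1<x_2<x_3<x_4$ whose
points force $r$ but not $q$. Then $y$ is incomparable with each $x_i$. Conversely, given
such points, evaluate $q$, $r$, $p_i$ as $\up y$, $\up x_1$, $\up x_{i+1}$.

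If $\dep(x)\ge\dep(y)+3$, take a chain $x=x_1<\dots<x_4$ with $\dep(x_4)\ge\dep(y)$. Some
$x_i$ is comparable with $y$, and the depths exclude $y<x_i$. Hence $x<y$.
\end{proof}

\subsection{Finitely generated frames}
A finite frame is \emph{$n$-generated} if its Heyting algebra of upsets is generated by
some upsets $U_1,\dots,U_n$. Given such a list of upsets, the \emph{colour} of $x$ is
$\{i:x\in U_i\}$. The following facts are standard; see \citep[Chapter 8]{CZ} and
\citep[Section 3.1]{Bez}.

\begin{theorem}\label{fg}
\begin{enumerate}
\item $U_1,\dots,U_n$ generate the upsets of a finite frame iff no point with a unique
immediate successor has the colour of that successor, and no two distinct points with the
same strict successors have the same colour.
\item In the dual space of a finitely generated Heyting algebra, the points of depth at
most $d$ form a finite clopen upset, and every other point lies below or is a point of
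depth $d+1$.
\end{enumerate}
\end{theorem}

By the first item, a point of an $n$-generated frame is determined by its colour and its
strict successors. So induction on $d$ gives a number $W(n,d)$, nondecreasing in $d$, which
bounds the number of points of depth at most $d$ in any such frame.

\subsection{Local tabularity and greatest lower bounds}
As in \citep{Moj}, a \emph{greatest lower bound} of $A$ with respect to $(\Gamma,\Lambda)$
is a weakest formula, modulo $\Lambda$, among those $B\in\Gamma$ with
$\Lambda\vdash B\to A$.

\begin{lemma}\label{lt}
For a logic $\Lambda$ the following are equivalent.
\begin{enumerate}
\item $\Lambda$ is locally tabular.
\item For every $n$ there is $j$ such that each member of $\lcal_{n,j+1}$ is
$\Lambda$-equivalent to a member of $\lcal_{n,j}$.
\item For every $n$ and every $\Gamma\subseteq\lcal_n$ containing $\bot$ and closed under
$\vee$, each $A\in\lcal_n$ has a greatest lower bound with respect to $(\Gamma,\Lambda)$.
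\item For every $n$, the $n$-generated finite rooted frames validating $\Lambda$ have
bounded depth.
\end{enumerate}
\end{lemma}
\begin{proof}
Item 1 gives item 2 at once. It gives item 3 by taking the disjunction of the finitely many
inequivalent lower bounds. It gives item 4 because the upsets of such a frame form a
quotient of $\lcal_n/\Lambda$. Under item 2, the list $\lcal_{n,j}$ is closed under all
connectives modulo $\Lambda$, so item 1 holds.

Suppose that $\lcal_n/\Lambda$ is infinite. By Theorem~\ref{fg}, its dual space has points
$x$ of every finite depth. The frames $\up x$ refute item 4. The sets of points of depth at
most $d$ form a strictly increasing chain in $\lcal_n/\Lambda$. If $\Gamma$ consists of the
formulas defining these sets or $\emptyset$, then $\top$ has no greatest lower bound, which
refutes item 3.
\end{proof}

\subsection{Counter machines}\label{sec-machines}
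A \emph{machine} $\mcal$ has counters $1,\dots,r$, with $r\ge1$, and states
$q_1,\dots,q_h$. Each state $q$ is halting or carries exactly one instruction, of one of
two forms:
\begin{itemize}
\item add one to counter $i$ and go to $q'$;
\item if counter $i$ is positive, subtract one and go to $q'$, otherwise go to $q''$.
\end{itemize}
We call $\mcal$ \emph{mortal} if it halts from every configuration, that is, from any state
and any values of the counters. The next lemma is due to \citep{KS}. We include a proof
because we shall reuse the machine.

\begin{lemma}\label{mortal}
Mortality is $\Pi^0_2$-hard.
\end{lemma}
\begin{proof}
It is $\Pi^0_2$-hard to decide whether a machine $P$, started in its initial state, halts
on every input \citep{Min}. Let $\mcal$ have a first counter $x$, a counter $y$, a clock, an
auxiliary counter for copying, and the counters of $P$. Its main loop is as follows. Empty
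all counters except $x$ and $y$, and add one to $y$. Copy $x$ to the input of $P$ and $y$ to
the clock, restoring $x$ and $y$. Simulate $P$, decreasing the clock at each step. Halt if
$P$ halts, and restart the main loop if the clock runs out.

Each inner loop decreases a counter. So from any configuration $\mcal$ halts or reaches the
start of the main loop. From there it halts iff $P$ halts on the current value of $x$.
Hence $\mcal$ is mortal iff $P$ is total.
\end{proof}

Counters and states are together called \emph{sorts}. We view a configuration as a multiset
of sorts, containing its state once and each counter as often as its value. A
\emph{type} $\kappa$ is one of the following pairs $\inp(\kappa)\Rightarrow\out(\kappa)$:
\begin{itemize}
\item the \emph{idle} type $\{i\}\Rightarrow\{i\}$, for each counter $i$;
\item the \emph{increment} $\{q\}\Rightarrow\{q',i\}$, for each instruction of the first
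form;
\item the \emph{decrement} $\{q,i\}\Rightarrow\{q'\}$ and the \emph{zero test}
$\{q\}\Rightarrow\{q''\}$ of $i$, for each instruction of the second form.
\end{itemize}
Types that are not idle are \emph{control} types. A \emph{step} is a finite multiset of
types which contains exactly one control type, and which does not contain both a zero test
of $i$ and the idle type of $i$. The inputs of a step add up to a configuration, and its
outputs add up to the next configuration. Every non-halting configuration is the input of
exactly one step. Thus a \emph{run} is a sequence of steps in which the output of each is
the input of the next.

Give sorts and types the following \emph{sizes}:
\[
m(i):=i+2,\qquad m(q_j):=(r+3)(h+j+1),\qquad m(\kappa):=\sum_{s\in\inp(\kappa)}m(s).
\]
All sizes are at least $3$. Division by $r+3$ shows that distinct types have distinct
sizes. For a control type $\kappa$ we have
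\begin{equation}\label{room}
3+\sum_{s\in\out(\kappa)}m(s)\ \le\ r+5+(r+3)(2h+1)\ \le\ 2m(\kappa)-1.
\end{equation}
Finally put $k:=3+\max_\kappa m(\kappa)$.

\section{Frames of runs and their reducts}\label{sec-frames}
Fix a machine $\mcal$. We first attach a frame to each finite run
(Section~\ref{sec-run}). Any axiom valid in this frame is valid in all its reducts, and a
reduct may forget much of the run. So we isolate some conditions which describe the run but
tolerate such losses (Section~\ref{sec-good}), and then check them in all reducts
(Section~\ref{sec-reducts}).

\subsection{The frame of a run}\label{sec-run}
Let $\rho=(S_0,\dots,S_{T-1})$ be a run with $T\ge1$. We define disjoint \emph{levels}
$V_0,\dots,V_{2T}$, and for each $x\in V_{n+1}$ a set $\mu(x)\subseteq V_n$ with at most two
elements. Each $V_n$ has a special point $z_n$ which belongs to no set $\mu(x)$, and
$\mu(z_{n+1})=\emptyset$.

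The level $V_{2t}$ will contain a three-element set $C_t$. It will also contain a
\emph{cell} of $m(s)$ points for each occurrence of a sort $s$ in the configuration at time
$t$. These sets are pairwise disjoint and omit $z_{2t}$. The level $V_0$ consists of just
these sets and $z_0$. Given $V_{2t}$ with $t<T$, continue as follows.
\begin{itemize}
\item Group the cells into \emph{gates}, one for each occurrence of a type in $S_t$. A gate
of type $\kappa$ is the union of one cell of each sort in $\inp(\kappa)$, so it has
$m(\kappa)$ points.
\item Apart from $z_{2t+1}$, the level $V_{2t+1}$ has one point $b_e$ for each set
$e=\{a,a'\}$ such that $a$ lies in a gate $g$ and $a'\in g\cup C_t$. Here $a=a'$ is allowed.
Put $\mu(b_e):=e$. We abbreviate these points by $b_{aa'}$ and $b_a$.
\item Apart from $z_{2t+2}$, the level $V_{2t+2}$ has $2m-1$ points for each gate
$g=\{a_1,\dots,a_m\}$, called the \emph{products} of $g$. Their $\mu$-values are the sets
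$\{b_{a_j}\}$ for $j\le m$ and $\{b_{a_j},b_{a_{j+1}}\}$ for $j<m$.
\item Among the products of a gate of type $\kappa$, choose a cell of each sort in
$\out(\kappa)$. Among the products of the control gate also choose $C_{t+1}$. There is room
for this by \eqref{room}.
\end{itemize}
We make one convention about the grouping. If an increment of $i$ is immediately followed
by a decrement of $i$, then the second gate takes the cell of sort $i$ produced by the
first.

The frame $F(\rho)$ has domain $V_0\cup\dots\cup V_{2T-1}\cup\{z_{2T}\}$. For $x\in V_n$ and
$y\in V_{n'}$ put
\[
x<y\quad\text{iff}\quad n\ge n'+2,\ \text{ or }\ n=n'+1\text{ and }y\notin\mu(x).
\]
This relation is clearly transitive, and $z_{2T}$ is the root.

\begin{lemma}\label{F-basic}
$F(\rho)$ validates $\lag$, has depth $2T$, and is $|V_0|$-generated.
\end{lemma}
\begin{proof}
The points incomparable with a given point lie on three levels, so Lemma~\ref{lag} applies.
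Each point of $V_{n+1}$ lies below at least two points of $V_n$. Hence depth equals level,
and no point has a unique immediate successor. Since $\mu$ is injective on each level,
distinct points with the same strict successors lie in $V_0$. By Theorem~\ref{fg}, the
singletons of $V_0$ are generators.
\end{proof}

\subsection{Good frames}\label{sec-good}
Let $H$ be any finite rooted frame. A \emph{move} leads from a point $x$ to a point of
$M(x)$, provided $|M(x)|\le k$, or to a point of $N(x)$, provided $|N(x)|\le k$. Let
$O_j(x)$ be the set of points reached from $x$ in at most $j$ moves. Two distinct points
$y,y'$ of equal depth are \emph{twins} if $M(y)=M(y')$ and this set has at most two
elements. A point $x$ is \emph{clean} if $O_5(x)$ contains no pair of twins.

The next definition describes a gate in terms of the order alone.

\begin{definition}\label{core}
A set $K\subseteq H_d$ is a \emph{core} of type $\kappa$ if $|K|=m(\kappa)$ and there is a
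three-element set $C\subseteq H_d\setminus K$ such that for every $x\in K$:
\begin{enumerate}[label=\textup{(C\arabic*)}]
\item $|M(x)|\le2$;
\item $y\mapsto M(y)$ is a bijection from $N(x)$ onto $\{\{x,x'\}:x'\in K\cup C\}$;
\item the point $x^+$ with $M(x^+)=\{x\}$ satisfies $1\le|N(x^+)|\le3$.
\end{enumerate}
\end{definition}

The type of a core is determined by its size, so we may write $\inp(K)$ and $\out(K)$. A
core $K\subseteq H_d$ \emph{feeds} a core $K'\subseteq H_{d+2}$ if some point of $K'$ misses
$x^+$ for some $x\in K$. We write $K\to_sK'$ if $K$ feeds $K'$ and
$s\in\out(K)\cap\inp(K')$.

A depth $d$ is \emph{inner} if $d\ge10$, $H_d\ne\emptyset$, and no node has depth in
$[d-10,d+10]$.

\begin{definition}\label{good}
$H$ is \emph{good} if the following hold for every inner depth $d$.
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item Every point of $H_d$ lies below every point of $H_{d-2}$.
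\item If $|H_d|\le4$, then $H_d$ has a full point which no point misses.
\item Suppose $|H_d|,|H_{d+1}|\ge3$, $x_0\in H_d$, $x_{j+1}$ misses $x_j$ for $j=0,1,2$, and
$x_3$ is clean. Then $x_0$ or $x_1$ belongs to a core.
\item $H_d$ contains at most one control core. If it contains a zero test of $i$, then it
contains no idle core of $i$.\item For each sort $s$, the relation $\to_s$ is a partial bijection between the cores in
$H_d$ and those in $H_{d+2}$.
\item If $K\subseteq H_d$ is a core, $s\in\out(K)$, and $H_{d+2}$ contains a control core,
then $K\to_sK'$ for some core $K'$.
\item Suppose $|H_d|\ge3$, and $K'\subseteq H_{d+2}$ is a core with a clean point $x'$. Then
for each $s\in\inp(K')$ there is a core $K$ with $K\to_sK'$. Moreover, some control core in
$H_d$ meets $O_4(x')$.
\end{enumerate}
\end{definition}

Given $\mcal$ and $H$, it is decidable whether $H$ is good.

\subsection{Reducts of the frame of a run}\label{sec-reducts}
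Throughout this subsection, $w$ is a point of $F(\rho)$ on level $\ell$, and $f$ is a
p-morphism from $\up w$ onto $H$. We fix an inner depth $d$ of $H$. Note that $\up w$
contains $z_{\ell-1}$ and all of $V_0,\dots,V_{\ell-2}$.

For $u\in H$, let $\lambda(u)$ be the least $n$ such that $f^{-1}(u)$ meets $V_n$. The
\emph{trace} of $u$ is $u^\circ:=f^{-1}(u)\cap V_{\lambda(u)}$. If $x\in u^\circ$, then
$u\le v$ holds iff $\up x$ meets $f^{-1}(v)$. This gives three facts.
\begin{enumerate}[label=(\alph*)]
\item If $u<v$, then $\lambda(u)>\lambda(v)$.
\item If $\lambda(u)\ge\lambda(v)+2$, then $u<v$.
\item If $\lambda(u)=\lambda(v)+1$ and $x\in u^\circ$, then $u\not<v$ iff
$v^\circ\subseteq\mu(x)$.
\end{enumerate}
A p-morphism may merge points of different levels. We first show that, away from nodes,
depth and $\lambda$ still differ only by a constant.

\begin{lemma}\label{align}
There is $n$ such that for $-2\le j\le4$ we have $V_{n+j}\subseteq\up w$,
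$H_{d+j}=\{u:\lambda(u)=n+j\}$ and $f(z_{n+j})\in H_{d+j}$.
\end{lemma}
\begin{proof}
For $i<\ell$ put $\zeta_i:=f(z_i)$ and $D(i):=\dep(\zeta_i)$. Then
\[
\lambda(u)<i\ \Rightarrow\ \zeta_i\le u,\qquad\qquad\lambda(u)>i\ \Rightarrow\ u<\zeta_i.
\]
By (a), a point with $\lambda\le i$ has depth at most $D(i)+1$, and so a point with
$\lambda\le i+1$ has depth at most $D(i)+2$. Therefore $D(0)=0$ and
$D(i)\le D(i+1)\le D(i)+2$. The root of $H$ is a node, so its depth exceeds $d+10$. Hence
$D(\ell-1)\ge d+9$.

Call $i$ \emph{regular} if $\lambda(\zeta_i)=i$. For regular $i$, the points with
$\lambda<i$ have depth less than $D(i)$, those with $\lambda=i$ have depth at most $D(i)$,
and those with $\lambda=i+1$ have depth exactly $D(i)+1$. So if $i-1$ and $i$ are both
regular, then $D(i)=D(i-1)+1$ and $H_{D(i)}=\{u:\lambda(u)=i\}$.

If $i\ge1$ is not regular, then $\zeta_{i-1}$ is a node. Only points $u$ with
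$\lambda(u)=i-1$ need checking. For these, $\zeta_i\le u$ and $\lambda(\zeta_i)\le i-1$
force $u=\zeta_i$ by (a), whence $u\le\zeta_{i-1}$.

Now let $i$ be least with $D(i)\ge d-2$. Then $i\ge2$ and
$d-6\le D(i-2)\le D(i-1)<d-2$. So $\zeta_{i-2}$ and $\zeta_{i-1}$ are not nodes. Thus $i-1$
and $i$ are regular, and $D(i)=d-2$. Inductively, for $j\le6$ the number $i+j$ is regular
and $D(i+j)=d-2+j$. This is less than $D(\ell-1)$, so $i+j\le\ell-2$. Take $n:=i+2$.
\end{proof}

We say that $H_{d+j}$ \emph{comes from} $V_{n+j}$. Between these depths, (c) describes the
relation of missing. In particular, $|M(u)|\le2$. Also $|N(v)|\le3$ if $v$ comes from an odd
level, and $|N(v)|\le k$ if $v^\circ$ meets a gate. We also use the following observation.
\begin{enumerate}[label=(d)]
\item Let $x\in V_{n+j+1}$, where $-2\le j\le3$. If at least two points of $H_{d+j}$ have
traces not contained in $\mu(x)$, then $f(x)\in H_{d+j+1}$ and $x\in f(x)^\circ$.
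\end{enumerate}
Indeed, $f(x)$ lies strictly below one of the two points, so $\lambda(f(x))>n+j$.

Call a point $x$ of $F(\rho)$ \emph{isolated} if $\{x\}$ is a trace. Call a gate
$g\subseteq V_{2t}$ \emph{alive} if all points of $g\cup C_t$ are isolated. In the next three
lemmas, $e$ is one of $d$, $d+1$, $d+2$.

\begin{lemma}\label{filter}
Let $H_e$ come from $V_{2t}$. Suppose that $y$ misses $x\in H_e$ and some point misses $y$.
Then $x^\circ=\{a\}$ and $y^\circ=\{b_a\}$ for some point $a$ of a gate $g$. If moreover
$|H_e|\ge3$ and $y$ has no twin in $N(x)$, then $g$ is alive.
\end{lemma}
\begin{proof}
By (c), $y^\circ$ is contained in the $\mu$-value of a product, so it consists of points
$b_a$. For each of them $x^\circ\subseteq\mu(b_a)=\{a\}$. This proves the first claim, and
shows that $M(y)=\{x\}$.

Suppose that $|H_e|\ge3$ and some $a'\in g\cup C_t$ is not isolated. Then $\{a\}$ is the
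only trace contained in $\{a,a'\}$. By (d), $v:=f(b_{aa'})$ belongs to $H_{e+1}$, and by (c),
$M(v)=\{x\}$. As $b_{aa'}\notin y^\circ$, we have $v\ne y$. So $v\in N(x)$ is a twin of $y$.
\end{proof}

\begin{lemma}\label{alive}
Let $H_e$ come from $V_{2t}$, and let $g\subseteq V_{2t}$ be an alive gate. Then $f[g]$ is a
core of the same type as $g$, with $C=f[C_t]$ and $f(a)^+=f(b_a)$. All products of $g$ are
isolated.
\end{lemma}
\begin{proof}
We have $|H_e|\ge6$, so by (d) every $p\in V_{2t+1}$ lies in a trace. If $\mu(p)$ meets $g$,
then $\mu(p)\subseteq g\cup C_t$ consists of isolated points, and hence
$M(f(p))=f[\mu(p)]$. If $p'$ lies in the same trace as $p$, then $\mu(p')\supseteq\mu(p)$ by
(c). So $\mu(p')$ also meets $g$, and by symmetry $p'=p$. Thus all such $p$ are isolated, and
(C2) follows.

Now $|H_{e+1}|\ge6$. The same argument, applied to the isolated points $b_a$ with $a\in g$,
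shows that each product $p$ of $g$ is isolated and that $M(f(p))=f[\mu(p)]$. So $f(b_a)$ is
missed by some point. The upper bounds in (C1) and (C3) were noted above.
\end{proof}

\begin{lemma}\label{recognize}
Every core $K\subseteq H_e$ is the image of an alive gate.
\end{lemma}
\begin{proof}
Let $x\in K$. By (C2), $|N(x)|\ge6$, so $H_e$ comes from an even level $V_{2t}$. The point
$x^+$ is missed and has no twin. By Lemma~\ref{filter}, $x^\circ=\{a\}$ with $a$ in an alive
gate $g$. By (C2) and Lemma~\ref{alive},
\[
K\cup C=\bigcup_{y\in N(x)}M(y)=f[g\cup C_t].
\]
The same reasoning shows that the trace of every point of $K$ lies in a gate. Hence
$K\subseteq f[g]$, and the two sets have equal size.
\end{proof}

\begin{theorem}\label{sound}
Every reduct of $F(\rho)$ is good.
\end{theorem}
\begin{proof}
We check the conditions at $d$. Condition (G1) follows from (b), and $f(z_n)$ witnesses (G2).
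Condition (G4) follows from Lemma~\ref{recognize} and the definition of a step.

(G3): One of $H_d$ and $H_{d+1}$ comes from an even level, say $H_{d+j}$. Apply
Lemma~\ref{filter} to $x_j$ and $x_{j+1}$. The trace of $x_j$ lies in a gate, so
$|N(x_j)|\le k$ and $N(x_j)\subseteq O_4(x_3)$. Since $x_3$ is clean, $x_{j+1}$ has no twin in
$N(x_j)$. So the gate is alive, and Lemma~\ref{alive} gives the core.

For the remaining conditions we may assume that $H_d$ comes from an even level $V_{2t}$,
since otherwise $H_d$ and $H_{d+2}$ contain no cores.

(G5): Let $g\subseteq V_{2t}$ and $g'\subseteq V_{2t+2}$ be alive gates. Then $f[g]$ feeds
$f[g']$ iff $g'$ contains a cell produced by $g$. The set $\out(f[g])\cap\inp(f[g'])$ can have
two elements only for an increment and a decrement of the same counter. In that case both
cells pass from $g$ to $g'$, by our convention. Hence $f[g]\to_sf[g']$ iff $g'$ contains a
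cell of sort $s$ produced by $g$. A gate produces at most one cell of sort $s$ and contains
at most one, so this relation is a partial bijection.

(G6): The control gate in $V_{2t+2}$ is alive, so the points of $C_{t+1}$ are isolated. The
cell of sort $s$ produced by the gate of $K$ consists of isolated points, by
Lemma~\ref{alive}. This cell is either part of the control gate or is itself an idle gate.
In both cases its gate is alive, and the image of that gate is the required $K'$.

(G7): Let $K'=f[g']$ with $g'$ alive. Let $Y$ be a cell of $g'$ or the set $C_{t+1}$, and
let $g$ be the gate that produced $Y$. The set $f[Y]\subseteq O_2(x')$ has at least three
points. Since $x'$ is clean, they have pairwise distinct sets $M$. These sets lie in
$O_3(x')\cap H_{d+1}$, which contains at most one full point. At most two distinct sets can
consist only of that point or be empty. So some $u\in f[Y]$ misses a point $y$ that is not
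full.

Let $y$ miss $x$, so that $x\in O_4(x')$. By Lemma~\ref{filter}, $x^\circ=\{a\}$ and
$y^\circ=\{b_a\}$ for some $a$. Here $a\in g$, because the trace of $u$ consists of a product
of $g$. Now $N(x)\subseteq O_5(x')$, so $y$ has no twin in $N(x)$, and $g$ is alive.

If $Y$ is the cell of sort $s$, we obtain $f[g]\to_sK'$. If $Y=C_{t+1}$, then $f[g]$ is a
control core containing $x$.
\end{proof}

\section{The logic of a machine}\label{sec-logic}
We now show that goodness can be enforced by finitely many axioms
(Section~\ref{sec-axioms}). Then we read off runs from good frames
(Section~\ref{sec-complete}) and derive the main theorem (Section~\ref{sec-main}).

\subsection{The system $\Lambda_\mcal$}\label{sec-axioms}

\begin{lemma}\label{small}
From $\mcal$ one can compute a number $\sigma$ with the following property. If a finite
rooted frame $G$ validates $\lag$ and is not good, then $G$ has a reduct with at most
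$\sigma$ points which is not good.
\end{lemma}
\begin{proof}
Suppose that one of the conditions fails at the inner depth $d$. Choose a set $X_0$ of at
most ten points as follows.
\begin{itemize}
\item For (G1), take the two offending points. For (G2), take $G_d$.
\item For (G3), take $x_0,\dots,x_3$ and three points from each of $G_d$ and $G_{d+1}$.
\item For (G4)--(G6), take one point from each of the at most three cores involved in the
failure.
\item For (G7), take $x'$ and three points of $G_d$.
\end{itemize}
Form $X_{j+1}$ from $X_j$ by adding, for each $x\in X_j$, exactly $\min(|M(x)|,k+1)$ points
of $M(x)$ and $\min(|N(x)|,k+1)$ points of $N(x)$. Form $X$ from $X_{10}$ by adding, for each
$e\in[d-10,d+10]$, a point of depth $e$ and a point incomparable with it. Then
$|X|\le10(2k+3)^{10}+42$. By Lemma~\ref{lag}, all depths in $X$ lie in $[d-12,d+13]$.

\medskip\noindent\emph{The reduct.}
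Let $w$ be a point of depth $d+20$, or the root if there is none. Then $\up w$ contains all
points of depth at most $d+17$. We partition $\up w$ into classes. The points of depth at
most $d-20$, if any, form one class. For the other points we proceed by induction on depth.
Each point of $X$ forms a class by itself. Two points outside $X$ are in the same class iff
they have equal depth and their sets of strict successors meet the same classes.

Points of one class see the same classes. So the classes form a frame $H$, and the quotient
map $f$ is a p-morphism. On points of depth at least $d-20$ it lowers depth by the constant
$\max(0,d-20)$. At most $41$ depths occur in $H$. If there are $c$ classes of depth less
than $e$, then there are at most $|X|+2^c$ classes of depth $e$. This gives a computable
bound $\sigma$ on $|H|$.

\medskip\noindent\emph{What $f$ preserves.}
For $x\in X$ and any $y\in\up w$, we have $f(y)\le f(x)$ iff $y\le x$. Hence the chosen
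incomparable pairs stay incomparable. A node is the only point of its depth, so the depth
corresponding to $d$ is inner in $H$.

Let $x\in X_j$ with $j<10$. Then $N(f(x))=f[N(x)]$, and $M(f(x))$ consists of the classes
contained in $M(x)$. By the choice of $X_{j+1}$, we have $|M(x)|\le k$ iff
$|M(f(x))|\le k$. In that case $M(x)\subseteq X_{j+1}$, and $f$ maps $M(x)$ bijectively onto
$M(f(x))$. The same holds for $N$. Consequently, for $x\in X_0$ and $j\le10$, the map $f$ is
a bijection from $O_j(x)$ onto $O_j(f(x))$. On $O_9(x)$ it preserves and reflects the sets
$M$ and $N$ of size at most $k$.

\medskip\noindent\emph{The failure persists.}
For (G1) and (G2) this is now immediate. In (G3)--(G7), the hypotheses on the number of
points are preserved by the choice of $X_0$. Whether $x$ is clean depends only on $O_5(x)$
and the small sets $M$ on it. A core containing $x$ lies in $O_2(x)$, and the conditions of
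Definition~\ref{core} refer only to the small sets $M$ and $N$ on $O_3(x)$. If $K$ feeds
$K'$, then by (C1)--(C3) each of the two cores meets $O_4(x)$ for every point $x$ of the
other. These remarks hold in any finite frame.

So every core occurring in the hypothesis or the conclusion of the failed instance meets
$O_4(x)$ for some $x\in X_0$, and the same is true in $H$ with $f(x)$ in place of $x$. Such
cores, their types, and the feeding relation between them correspond under $f$. Hence the
hypothesis holds in $H$ and the conclusion fails in $H$.
\end{proof}

\begin{definition}
$\Lambda_\mcal:=\IPC+A_\mcal$, where $A_\mcal$ is the conjunction of $\lag$ and the formulas
$\chi(H)$, for $H$ ranging up to isomorphism over the rooted frames with at most $\sigma$
points that are not good.
\end{definition}

The formula $A_\mcal$ is computable from $\mcal$.

\begin{corollary}\label{frames}
Every frame $F(\rho)$ validates $\Lambda_\mcal$. Every finite rooted frame validating
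$\Lambda_\mcal$ is good.
\end{corollary}
\begin{proof}
The first claim follows from Lemma~\ref{F-basic} and Theorems~\ref{sound}
and~\ref{jankov}. The second follows from Lemma~\ref{small} and Theorem~\ref{jankov}.
\end{proof}

\subsection{From good frames to runs}\label{sec-complete}

\begin{lemma}\label{extract}
Let $G$ be an $n$-generated finite rooted frame of $\Lambda_\mcal$, of depth at least $b$.
Suppose that all points with depth in $[a,b]$ have the same colour, where $b\ge a+50$. Then
$\mcal$ has a run of at least $(b-a-39)/2$ steps, from a configuration whose counters are at
most $2^{W(n,a+16)}$.
\end{lemma}
\begin{proof}
If a node had depth $e\in[a,b-1]$, it would be the only immediate successor of any point of
depth $e+1$. This contradicts Theorem~\ref{fg}. So all depths in $I:=[a+10,b-11]$ are inner.
By Corollary~\ref{frames}, conditions (G1)--(G7) hold at them.

Let $d\in I$. By (G1) and Lemma~\ref{lag}, the strict successors of $x\in G_d$ are all the
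points of smaller depth outside $M(x)$. So by Theorem~\ref{fg},
\begin{equation}\label{inj}
M\text{ is injective on }G_d\text{ for }d\in I.
\end{equation}
In particular, all points with depth in $[a+15,b-16]$ are clean. We proceed in four steps.

\medskip\noindent\emph{1. For $d\in I$, some point of $G_d$ is not full.}
Otherwise, by \eqref{inj}, $G_d$ consists of a single full point, and that point is a node.

\medskip\noindent\emph{2. If $d,d+1\in I$, then $|G_d|\ge3$.}
Take $x\in G_{d+1}$ which is not full, and suppose $|G_d|\le2$. By (G2), $G_d$ has a full
point $y$ with $x<y$. Then $x$ misses the other point of $G_d$. So $y$ is the only immediate
successor of $x$, contrary to Theorem~\ref{fg}.

\medskip\noindent\emph{3. There is a core with depth in $[b-21,b-18]$.}
Let the \emph{rank} of $x$ be the largest $j$ for which there are points $x=x_j,\dots,x_0$,
each missing the next. By \eqref{inj}, a depth in $[a+12,b-11]$ has at most one point of rank
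$0$, at most two of rank at most $1$, and at most four of rank at most $2$.

We claim that some point with depth in $[b-18,b-16]$ has rank at least $3$. If there is none
in $G_{b-18}\cup G_{b-17}$, then each of these two sets has at most four points. By (G2) and
\eqref{inj}, no full point in them is missed. By step 1, take a point of $G_{b-16}$ which is
not full. It misses a point which is not full, and that point misses a further point which is
not full. So its rank is at least $3$. This proves the claim, and (G3) gives the core.

\medskip\noindent\emph{4. The run.}
Starting from this core, apply (G7) repeatedly. We obtain control cores at depths
\[
d_0,\ d_0+2,\ \dots,\ d_0+2T,\qquad\text{where }d_0\in\{a+15,a+16\}\text{ and }
b-23\le d_0+2T\le b-20.
\]
Let $S_t$ be the multiset of the types of all cores in $G_{d_0+2t}$. By (G4), $S_t$ is a
step. Let $t<T$ and let $s$ be a sort. By (G5), (G6) and (G7), the relation $\to_s$ is a
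bijection between the cores $K\subseteq G_{d_0+2t}$ with $s\in\out(K)$ and the cores
$K'\subseteq G_{d_0+2t+2}$ with $s\in\inp(K')$. So the output of $S_t$ is the input of
$S_{t+1}$, and we have a run with $T\ge(b-a-39)/2$. Its initial counters are bounded by the
number of subsets of $G_{d_0}$.
\end{proof}

\subsection{Undecidability of local tabularity}\label{sec-main}

\begin{theorem}\label{reduction}
$\Lambda_\mcal$ is locally tabular iff $\mcal$ is mortal.
\end{theorem}
\begin{proof}
Suppose that $\mcal$ has an infinite run. The frames of its initial segments validate
$\Lambda_\mcal$ by Corollary~\ref{frames}. By Lemma~\ref{F-basic}, they have unbounded depth
and a common number of generators. So $\Lambda_\mcal$ is not locally tabular, by
Lemma~\ref{lt}.

Suppose that $\mcal$ is mortal, and fix $n$. Only finitely many configurations have counters
below a given bound, so the runs starting from them have bounded length. By
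Lemma~\ref{extract}, there is a nondecreasing function $\beta$ with the following property.
In an $n$-generated finite rooted frame of $\Lambda_\mcal$, every interval of depths $[a,b]$
on which the colour is constant satisfies $b\le\beta(a)$.

Let $G$ be such a frame, with generators $U_1,\dots,U_n$. For $U_i\ne G$, let $d_i$ be the
least depth of a point outside $U_i$. All points of depth less than $d_i$ belong to $U_i$. By
Lemma~\ref{lag}, no point of depth at least $d_i+3$ does. So the depths of $G$ are covered by
at most $n$ intervals $[d_i,d_i+2]$ and at most $n+1$ intervals of constant colour. The end
of each of these intervals is bounded in terms of its beginning. Going through them in
order, we get a bound on the depth of $G$ which depends only on $n$ and $\mcal$. By
Lemma~\ref{lt}, $\Lambda_\mcal$ is locally tabular.
\end{proof}

\begin{theorem}\label{main}
The set of formulas $A$ such that $\IPC+A$ is locally tabular is $\Pi^0_2$-complete. In
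particular, it is undecidable.
\end{theorem}
\begin{proof}
Derivability in $\IPC+A$ is $\Sigma^0_1$, uniformly in $A$. So item 2 of Lemma~\ref{lt} is a
$\Pi^0_2$ condition on $A$. Hardness follows from Lemma~\ref{mortal} and
Theorem~\ref{reduction}.
\end{proof}

\begin{corollary}\label{cor-atoms}
There is no computable function $A\mapsto n(A)$ such that $\IPC+A$ is locally tabular
whenever $\lcal_{n(A)}/(\IPC+A)$ is finite.
\end{corollary}
\begin{proof}
Finiteness of $\lcal_n/(\IPC+A)$ is $\Sigma^0_1$ in $n$ and $A$, as in Lemma~\ref{lt}. So such
a function would make local tabularity $\Sigma^0_1$.
\end{proof}

\begin{corollary}\label{cor-growth}
Let $\gamma$ be a computable function. There is a finitely axiomatized locally tabular logic
in which, for every sufficiently large $n$, some formula of $\lcal_n$ is not equivalent to
any $B\in\lcal_n$ with $\cto(B)\le\gamma(n)$.
\end{corollary}
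\begin{proof}
Let $\delta(n)$ be the length of the list $\lcal_{n,\gamma(n)}$. Take a total machine $P$
which on input $x$ runs for more than $\max_{n\le4x+4}\delta(n)$ steps. Let $\mcal$ be the
mortal machine built from $P$ in Lemma~\ref{mortal}, so that $\Lambda_\mcal$ is locally
tabular.

Start $\mcal$ at its main loop, with first counter $x$ and all other counters zero. The
resulting run $\rho$ is at least as long as the run of $P$ on $x$. The level $V_0$ of
$F(\rho)$ has $3x+c$ points, where $c$ does not depend on $x$. For large $n$ put
$x:=\lfloor(n-c)/3\rfloor$, so that $3x+c\le n\le4x+4$. Then $F(\rho)$ is an $n$-generated
frame of $\Lambda_\mcal$ with more than $\delta(n)$ upsets. Hence $\lcal_n/\Lambda_\mcal$ has
more than $\delta(n)$ elements.
\end{proof}

Our frames store the counters in antichains of unbounded size. The proof therefore says
nothing about the following restriction of the problem.

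\begin{question}
For a fixed $w\ge3$, is local tabularity decidable for finitely axiomatized logics of width
at most $w$?
\end{question}

\appendix
\section{List of symbols}
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|l|c|}
\hline
\textbf{Symbol}&\textbf{Meaning}&\textbf{Section}\\ \hline\hline
$\lcal_n$, $\cto$&formulas in $n$ atoms; nesting depth of implications&\ref{sec-lang}\\ \hline
$G_d$&points of depth $d$&\ref{sec-kripke}\\ \hline
$M(x)$, $N(x)$&points missed by $x$; points that miss $x$&\ref{sec-kripke}\\ \hline
$\chi(H)$, $\lag$&Jankov formula; axiom bounding incomparability&\ref{sec-kripke}\\ \hline
$m(\kappa)$, $k$&size of a type; largest size plus three&\ref{sec-machines}\\ \hline
$F(\rho)$, $V_n$, $\mu$&frame of a run; its levels; prescribed missed sets&\ref{sec-run}\\ \hline
$O_j(x)$&points within $j$ moves of $x$&\ref{sec-good}\\ \hline
$K\to_sK'$&the core $K$ passes the sort $s$ to $K'$&\ref{sec-good}\\ \hline
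$\lambda(u)$, $u^\circ$&first level of a fibre; its trace&\ref{sec-reducts}\\ \hline
$\Lambda_\mcal$&logic of the machine $\mcal$&\ref{sec-axioms}\\ \hline
\end{tabular}
\end{center}

\end{document}
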